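\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\hJ}{\hat J}
\DeclareMathOperator{\cl}{cl}

\title[The Arnold conjecture for odd-symplectic forms]{On the Arnold conjecture for odd-symplectic forms on circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
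An odd-symplectic form that is cohomologous and $C^1$-close to a Zoll one has more closed characteristics than the cup-length of the base of the associated circle bundle. We prove, in every dimension, that $C^0$-closeness suffices. For bundles with semipositive curvature, including those of all Zoll contact forms, we replace closeness by a taming condition and an explicit isoperimetric bound on the slope of the characteristics. The bound is sharp in every dimension: at the threshold there are examples with no closed characteristic. No contact type or stability condition is imposed. As an application, a magnetic field on a flat $2m$-torus whose Lorentz force deviates from a constant orthogonal complex structure by an angle less than $\arcsin\frac13$ has at least $3m$ contractible periodic orbits on every energy level. For $m=1$ this is a theorem of Arnold.
\end{abstract}

\maketitle

\section{Introduction}

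\subsection{Odd-symplectic forms}
Let $\Sigma$ be a closed connected manifold of dimension $2n-1\geq3$. The structure carried by a regular energy level of a Hamiltonian system is the following.

\begin{definition}
A closed $2$-form on $\Sigma$ is \textbf{odd-symplectic} if its kernel is a line field. The leaves of this line field are its \textbf{characteristics}. The form is \textbf{Zoll} if its kernel is spanned by the generator $R$ of a free action of $S^1=\R/\Z$.
\end{definition}

Throughout, $\Omega_0$ is a Zoll form and $\pi:\Sigma\to B$ is its circle bundle, so that $\Omega_0=\pi^*\omega$ for a symplectic form $\omega$ on $B$. We fix a connection form $\alpha$ and write
\[
\xi=\ker\alpha,\qquad d\alpha=\pi^*\nu .
\]
We also fix an $\omega$-tame almost complex structure $J_0$ on $B$ and a $J_0$-invariant metric, and lift both to $\xi$. A $2$-form $\Omega$ \emph{tames} a complex structure $J$ on $\xi$ if $\Omega(w,Jw)>0$ for $0\neq w\in\xi$. A closed form with this property is odd-symplectic, and its kernel is spanned by a unique vector field
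\[
X=R+Y,\qquad Y\in\xi .
\]
We call $Y$ the \emph{slope} of $\Omega$. The \emph{period} of a loop $\gamma$ in $\Sigma$ is $\int_\gamma\alpha$. The cup-length $\cl(B)$ is the largest number of real cohomology classes of positive degree with non-zero product.

\subsection{Closed characteristics of odd-symplectic forms}
If $\Sigma=B\times S^1$ and $\Omega=\omega+dH\wedge dt$, the closed characteristics of period one are the fixed points of a Hamiltonian diffeomorphism. The cup-length form of the Arnold conjecture asks for $\cl(B)+1$ of them. We study the same question on an arbitrary circle bundle, where there is in general no global section and no return map.

\begin{definition}\label{def:semi}
The triple $(\Omega_0,\alpha,J_0)$ is \textbf{semipositive} if $h:=\nu(\cdot,J_0\cdot)$ is symmetric and positive semidefinite, and $\Omega_0$ vanishes on $\pi_2(\Sigma)$. A closed form $\Omega$ cohomologous to $\Omega_0$ is then \textbf{admissible} if there is a smooth path $(J_\tau)_{\tau\in[0,1]}$ of complex structures on $\xi$, starting at $J_0$, such that
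\[
\Omega_\tau:=(1-\tau)\Omega_0+\tau\Omega\ \text{ tames } J_\tau,
\qquad d\alpha(\cdot,J_\tau\cdot)=h \ \text{ on }\xi .
\]
\end{definition}

A Zoll contact form with a compatible $J_0$ is semipositive. So is the trivial bundle over a symplectically aspherical manifold. Every form cohomologous to $\Omega_0$ that tames $J_0$ is admissible, however far it is from $\Omega_0$.

Let $\ell_h$ denote length with respect to $h$. For $x\in\R$ define
\begin{equation}\label{eq:profile}
I(x)=\inf\Big\{\sum_j\ell_h(\partial D_j)\ :\ \sum_j\int_{D_j}\nu=x\Big\},
\qquad
\Lambda=\sup_{x>0}\frac{I(x)}{1+x}.
\end{equation}
The infimum is over finite families of smooth maps $D_j$ from the disc to $B$, and $\inf\emptyset=\infty$. Our main result is the following. It is proved in Section~\ref{sec:main}, and the examples are given in Section~\ref{sec:examples}.

\begin{theorem}\label{thm:global}
Let $(\Omega_0,\alpha,J_0)$ be semipositive. Every admissible form $\Omega$ whose slope satisfies
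\[
\max_\Sigma|Y|_h<\Lambda
\]
has at least $\cl(B)+1$ geometrically distinct closed characteristics.

The bound is sharp. In every dimension $2n-1\geq3$ there are a semipositive triple and an admissible form with $|Y|_h\equiv\Lambda$ that has no closed characteristic.
\end{theorem}

If $\nu=0$ then $\Lambda=\infty$, and we recover the cup-length estimate of Floer and Hofer for aspherical manifolds \cite{Flo,Hof88}. For an arbitrary Zoll form we prove a perturbative version.

\begin{theorem}\label{thm:local}
For every Zoll form $\Omega_0$ and every choice of $\alpha$, $J_0$ and metric, there is $\epsilon>0$ with the following property. Every closed form $\Omega$ that is cohomologous to $\Omega_0$, tames $J_0$ and has slope $|Y|\leq\epsilon$ has at least $\cl(B)+1$ geometrically distinct closed characteristics of period at most $\frac54$. In particular, this holds on a $C^0$-neighbourhood of $\Omega_0$ in its cohomology class.
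\end{theorem}

We refer to the settings of these two theorems as the \emph{global case} and the \emph{local case}.

Seifert proved that a vector field $C^0$-close to the Hopf field on $S^3$ has a closed orbit \cite{Sei}. Arguments of this kind detect only the Euler characteristic of the base. The search for stronger bounds for closed $2$-forms goes back to Arnold \cite{Arn} and Ginzburg \cite{Gin87}. The survey \cite{Gin96} discusses this problem, the three-dimensional case, and the horocycle flow, which shows that some restriction on the slope is necessary. For trivial bundles, $C^0$-small Hamiltonian vector fields were treated by Weinstein \cite{Wei}. For contact forms there are multiplicity results under pinching conditions \cite{EL,AGH}.

For general odd-symplectic forms in higher dimensions, the results known to us require $C^1$-closeness \cite{Gin87,Ker,BK,San}. In that range the problem reduces to finding critical points of a function on $B$. Such a reduction also underlies the local systolic inequality, conjectured by Benedetti and Kang \cite{BK} and proved by Sanjay \cite{San} following the contact case \cite{AB}. It rests on the implicit function theorem and needs control of the derivative of $Y$.

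We use holomorphic spheres in a ruled manifold instead, in the tradition of \cite{HV,Hof93}. The difficulty is that $\Omega$ need not be stable, so the symplectic energy of a curve does not bound its area. In this generality Fish and Hofer \cite{FH} obtained bounds that grow exponentially along the symplectization. Our main observation is that the isoperimetric inequality gives a barrier which the periods of the level sets of a curve can cross in only one direction. The resulting bounds are uniform, and a Lusternik--Schnirelmann argument in the spirit of \cite{Flo,Hof88} applies.

\subsection{Main technical results}\label{sec:tech}
Let $p:P\to B$ be the fibrewise compactification of the Hermitian line bundle with unit circle bundle $\Sigma$. Let $B_-$ and $B_+$ be its zero and infinity sections, and $\mathsf F\in H_2(P;\Z)$ the class of a fibre. We identify $P\setminus(B_-\cup B_+)$ with $\R\times\Sigma$ by $(r,x)\mapsto e^{2\pi r}x$. In the local case we put $J_\tau=J_0$ and define $\Omega_\tau$ as above.

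For $L>1$ choose a smooth function $\beta_L:\R\to[0,1]$ that equals $1$ on $[-L,L]$, vanishes for $|r|\geq L+1$, and satisfies $|\beta_L'|\leq2$. For $\tau\in[0,1]$ put $\beta=\tau\beta_L(r)$ and define $\hJ=\hJ^\tau_L$ by
\[
\hJ\partial_r=R+\beta Y,\qquad \hJ|_\xi=J_\beta .
\]
Where $\beta=0$, this is the fibrewise complex structure plus the horizontal lift of $J_0$. Hence it extends smoothly to $P$.

Near $B_\pm$, a holomorphic curve $u$ is a holomorphic section of a line bundle over $v:=p\circ u$. Thus a sphere not contained in $B_\pm$ meets it in isolated points of positive multiplicity. A sphere in the class $\mathsf F$ meets each of $B_\pm$ once, transversally.

We write $r$ also for $r\circ u$. For a regular value $c$, the circles in $\{r=c\}$ are oriented as the boundary of $\{r\leq c\}$ and regarded as loops in $\Sigma$. If $[u]=\mathsf F$, we denote by $C(c)$ the component of $\{r\leq c\}$ that meets $B_-$. The constants $0<T_-\leq1\leq T_+$ below are defined in Section~\ref{sec:window} and do not depend on $L$.

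\begin{theorem}\label{thm:levels}
Consider the space of pairs $(\tau,u)$, where $u$ is an unparametrized $\hJ_L^\tau$-holomorphic sphere in the class $\mathsf F$. In both cases it has a compact and open subset $\M_L$, containing all pairs with $\tau=0$, such that for every $(\tau,u)\in\M_L$ and every regular value $c$:
\begin{enumerate}
\item all components of $\{r\leq c\}$ are discs;
\item the period of $\partial C(c)$ is at least $T_-$;
\item the sum of the periods of all circles in $\{r=c\}$ is at most $T_+$.
\end{enumerate}
In the local case, every level is regular, connected and small.
\end{theorem}

Here a loop is \emph{small} if the diameter of its projection is less than the convexity radius of $B$. Theorem~\ref{thm:levels} is proved in Sections~\ref{sec:globalproof} and~\ref{sec:localproof}. We write $\M_L^1$ for the set of curves in $\M_L$ with $\tau=1$.

Let $\Gamma$ be a finite union of closed characteristics. A tubular neighbourhood $\V$ of $\Gamma$ carries a map $\theta:\V\to\R/\Z$, with bounded derivative, that restricts to an orientation preserving diffeomorphism on each circle of $\Gamma$. We say that a sphere $u$ is \emph{trapped at} $c$ if
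\[
u(S^2)\cap\big([c-1,c+1]\times\Sigma\big)\subset\R\times\V
\]
and the integral of $d\theta$ over a regular level in $(c-1,c+1)$ is non-zero. By Stokes' theorem, this integer does not depend on the level. The next result is proved in Section~\ref{sec:LS}.

\begin{theorem}\label{thm:LS}
Let $k=\cl(B)$.
\begin{enumerate}
\item Every point of $P$ lies on a curve in $\M^1_L$.
\item Every finite union of closed characteristics has a tubular neighbourhood $\V$ with the following property. For all $L$ and all $r_1,\dots,r_k\in\R$, some curve in $\M^1_L$ is trapped at none of the $r_j$.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}

\subsubsection{The period window}\label{sec:window}
In the local case we put $T_-=\frac34$ and $T_+=\frac54$. A closed characteristic of period $T\leq\frac54$ projects to a loop of length at most $\epsilon T$, so $T$ differs from an integer by $O(\epsilon^2T^2)$. We take $\epsilon$ so small that every such characteristic is small and has period greater than $\frac23$.

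In the global case put $\lambda=\max|Y|_h$ and
\[
G=\{T>0: I(T-1)>\lambda T\}.
\]
The function $I$ is even and subadditive, and $I(0)=0$. Thus $1\notin G$. The hypothesis $\lambda<\Lambda$ says that $G$ meets $(1,\infty)$.

\begin{lemma}\label{lem:gap}
The set $G$ is open, and the component of $(0,\infty)\setminus G$ containing $1$ is a compact interval $[T_-,T_+]$, possibly a point. If $y>0$ and $I(y)\leq\lambda y$, then $y>T_+-T_-$. In particular, a periodic orbit of $X$ that is contractible in $\Sigma$ has period greater than $T_+-T_-$.
\end{lemma}

\begin{proof}
If $\nu\equiv0$, then $I=\infty$ away from $0$ and $T_\pm=1$. Otherwise, small discs at a point where $\nu\neq0$ give $I(y)=O(\sqrt{|y|})$ as $y\to0$. By subadditivity $I$ is finite and continuous, so $G$ is open.

Suppose that $G$ misses $(0,1)$, so that $I(y-1)\leq\lambda y$ for $0<y<1$. Letting $y\to0$ gives $I(1)=I(-1)=0$. Subadditivity then gives $I(y)\leq\lambda y$, first on $(0,1)$ and then for all $y>0$. This contradicts $\lambda<\Lambda$. So $G$ meets both sides of $1$.

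Now let $I(y)\leq\lambda y$ with $0<y\leq T_+-T_-$. Choose $T\in G\cap(T_+,T_++y)$. Then $T-y\in[T_-,T_+]$, but
\[
I(T-y-1)\geq I(T-1)-I(y)>\lambda(T-y),
\]
a contradiction. Finally, a contractible orbit of period $y$ has $h$-length at most $\lambda y$ and bounds a disc of $d\alpha$-area $y$.
\end{proof}

A closed characteristic is \emph{short} if it has an iterate that is freely homotopic to a fibre of $\pi$ and has period in $[T_-,T_+]$. This iterate is unique. In the local case it is the simple orbit. In the global case the fibre is central in $\pi_1(\Sigma)$, so two such iterates would differ by a contractible iterate of period at most $T_+-T_-$, contradicting Lemma~\ref{lem:gap}. We always parametrize a short characteristic by this iterate. The union of all short characteristics is compact.

\subsubsection{The action}
Write $\Omega=\Omega_0+d\vartheta$. The \emph{action} of a loop $\gamma$ is
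\[
\A(\gamma)=\int_D\omega+\int_\gamma\vartheta,
\]
where $D$ is a disc bounded by $\pi\circ\gamma$, chosen as follows. In the local case $\gamma$ is small and $D$ lies in a convex ball; this is the action used in \cite{BK,San}. In the global case $\gamma$ is freely homotopic to a fibre, and we require $\int_D\nu=\int_\gamma\alpha-1$. The projection of a homotopy is such a disc. Two such discs form a sphere of zero $\nu$-area. This sphere lifts to $\Sigma$, and so has zero $\omega$-area. In both cases $\A$ is continuous under uniform convergence of loops of bounded length.

For a curve in $\M_L$, the disc $v|_{C(c)}$ computes $\A(\partial C(c))$. In the global case this follows from Stokes' theorem. In the local case the disc is swept out by small loops, so it is homotopic, relative to its boundary, to a disc in a convex ball. Hence for regular values $c<c'$,
\begin{equation}\label{eq:action}
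\int_{C(c')\setminus C(c)}u^*\Omega=\A(\partial C(c'))-\A(\partial C(c)).
\end{equation}

\subsubsection{Holomorphic curves}
Write a tangent vector of $\R\times\Sigma$ as $e=a\,\partial_r+b\,(R+\beta Y)+w$ with $w\in\xi$. Then $\hJ e=-b\,\partial_r+a\,(R+\beta Y)+J_\beta w$, so
\begin{equation}\label{eq:dralpha}
dr\wedge\alpha\,(e,\hJ e)=a^2+b^2 .
\end{equation}
The closed form $\widetilde\Omega=p^*\omega+d(\beta\vartheta)$ on $P$ restricts to $\Omega_\beta$ on $\xi$. By Young's inequality there are $K_0,K_1>0$, independent of $L$ and $\tau$, with
\begin{equation}\label{eq:young}
\widetilde\Omega(e,\hJ e)\geq K_0|w|^2-K_1(a^2+b^2).
\end{equation}

For a holomorphic curve $u^*\alpha=-dr\circ j$, so $\alpha$ is positive along regular level circles. We parametrize them by $\alpha(\dot\gamma)=1$. Then
\begin{equation}\label{eq:frame}
\dot\gamma=R+\beta Y+W,\qquad -\hJ\dot\gamma=\partial_r-J_\beta W,\qquad W\in\xi .
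\end{equation}
The pair $(-\hJ\dot\gamma,\dot\gamma)$ is a positive frame of the curve, and $dr(-\hJ\dot\gamma)=1$.

We use the following standard facts. The first three are in \cite[Chapters 3--5]{MS} and the last is in \cite{Sik}.
\begin{itemize}
\item \emph{Compactness.} On a closed symplectic manifold, holomorphic spheres in a fixed class, for almost complex structures converging smoothly to a tame one, subconverge to a stable map in that class. If the limit has one component, the convergence is smooth after reparametrization.
\item \emph{Transversality.} After a generic perturbation, in an open set, of a path of almost complex structures, the simple spheres meeting that set form an oriented manifold of the expected dimension. A regular endpoint of the path may be kept fixed.
\item \emph{Mean value inequality.} Holomorphic discs in a compact set whose area is below a certain threshold satisfy uniform interior gradient bounds.
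\item \emph{Monotonicity.} In a manifold of bounded geometry, a closed non-constant holomorphic curve through the centre of a ball of small radius $\delta$ has area at least a fixed multiple of $\delta^2$ in that ball.
\end{itemize}

\subsection{Applications}

\subsubsection{Odd-symplectic forms on spheres}
For the Hopf fibration, Theorem~\ref{thm:global} gives a quantitative Hamiltonian form of Seifert's theorem. The proof is in Section~\ref{sec:examples}.

\begin{corollary}\label{cor:sphere}
Let $\Omega$ be a closed $2$-form on $S^{2n-1}\subset\C^n$ that is positive on all complex tangent lines. If its characteristics everywhere make an angle less than $\arcsin\frac13$ with the Hopf circles, then at least $n$ of them are closed.
\end{corollary}

\subsubsection{Magnetic systems}
Let $\T$ be the quotient of $\C^m$ by a lattice, with the flat metric. A closed $2$-form $\sigma$ on $\T$ has a Lorentz force $\Phi$, defined by $\sigma_q(a,a')=\langle\Phi(q)a,a'\rangle$. Magnetic geodesics are the solutions of $\ddot q=\Phi(q)\dot q$.

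For $m=1$ and nowhere vanishing $\sigma$, Arnold \cite{Arn} deduced from the Conley--Zehnder theorem that every energy level carries three contractible closed magnetic geodesics. His argument uses a global section, which is special to dimension two. In higher dimensions, closed orbits are known at low energies \cite{GK,Ker,GG,Ush,ABM} and at almost every energy \cite{GK}. The following theorem, proved in Section~\ref{sec:magnetic}, covers every energy.

\begin{theorem}\label{thm:magnetic}
Suppose that for all $q\in\T$ and all unit vectors $z$, the vector $\Phi(q)z$ is non-zero and makes an angle less than $\arcsin\frac13$ with $iz$. Then every positive energy level carries at least $3m$ distinct contractible closed magnetic geodesics. Their periods in time are at most $8\pi/(3\min\langle\Phi z,iz\rangle)$, independently of the energy.
\end{theorem}

The hypothesis holds if $\|\Phi-fi\|<f/3$ for some positive function $f$. In particular it holds for every K\"ahler form whose largest eigenvalue is, at each point, less than twice the smallest. For $m=1$ it says only that $\sigma$ is positive.

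We do not know whether the angle $\arcsin\frac13$ is optimal in these two applications. We also leave open whether taming can be dropped from Theorem~\ref{thm:local}, and we do not treat the Morse inequalities for non-degenerate forms.

\section{Proof of Theorems \ref{thm:global} and \ref{thm:local}}\label{sec:main}

We assume Theorems~\ref{thm:levels} and~\ref{thm:LS} and prove the following more precise statement.

\begin{proposition}\label{prop:main}
In both cases there is a short characteristic.
\begin{enumerate}
\item If there are finitely many short characteristics, they have at least $\cl(B)+1$ distinct actions.
\item If all short characteristics have the same action, then every characteristic is closed and short.
\end{enumerate}
\end{proposition}

Let $u\in\M^1_L$. On the \emph{neck} $\{|r|\leq L\}$ we have $\Omega(e,\hJ e)=\Omega(w,J_1w)\geq0$. For levels in the neck put
\[
E_u(c,c')=\int_{\{c\leq r\leq c'\}}u^*\Omega,
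\qquad
\varepsilon_u(c)=\int_{\{r=c\}}\Omega(W,J_1W)\,dt ,
\]
the latter for regular $c$. By \eqref{eq:frame} and the coarea formula, $E_u(c,c')\geq\int_c^{c'}\varepsilon_u$.

\begin{lemma}\label{lem:energy}
For all $L$ and all $u\in\M^1_L$ we have $E_u(-L,L)\leq2K_1T_+$.
\end{lemma}

\begin{proof}
Since $p_*\mathsf F=0$, the integral of $u^*\widetilde\Omega$ over $S^2$ vanishes. The neck contributes $E_u(-L,L)$. The region $|r|\geq L+1$ contributes a non-negative amount. By \eqref{eq:dralpha} and \eqref{eq:young}, the remaining region contributes at least
\[
-K_1\int_{\{L\leq|r|\leq L+1\}}u^*(dr\wedge\alpha)\geq-2K_1T_+,
\]
where we used Theorem~\ref{thm:levels}(3).
\end{proof}

In the next two lemmas $u_i\in\M^1_{L_i}$, and all levels lie in the neck.

\begin{lemma}\label{lem:limit}
Let $c_i$ be regular values with $\varepsilon_{u_i}(c_i)\to0$. After passing to a subsequence, $\partial C(c_i)$ converges uniformly to a short characteristic $\gamma$, and the total length of the other circles in $\{r=c_i\}$ tends to zero. If $c_i'>c_i$ is a second such sequence, with limit $\gamma'$, then
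\[
E_{u_i}(c_i,c_i')\longrightarrow\A(\gamma')-\A(\gamma).
\]
\end{lemma}

\begin{proof}
The level circles solve $\dot\gamma=X+W$. Their total period is at most $T_+$, and $\int|W|\to0$. By the Arzel\`a--Ascoli theorem, any sequence of them with periods bounded away from zero subconverges, with bounded length, to a periodic orbit of $X$. The loop $\partial C(c_i)$ is freely homotopic to a fibre and has period in $[T_-,T_+]$. So its limit is short.

Other circles occur only in the global case. They bound discs that miss $B_\pm$, so they are contractible in $\Sigma$. Their periods are at most $T_+-T_-$. By Lemma~\ref{lem:gap}, the largest of these periods tends to zero. Embed $\Sigma$ in a Euclidean space. For a circle of period $y$, the identity $\int X(\gamma)\,dt=-\int W\,dt$ gives
\[
y\min|X|\leq Ky\Big(y+\int|W|\Big)+\int|W|
\]
with a fixed constant $K$. For small $y$ this bounds $y$, and hence the length of the circle, by a fixed multiple of $\int|W|$. Summing over the circles proves the first assertion.

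The energy $E_{u_i}(c_i,c_i')$ differs from the integral in \eqref{eq:action} by the integrals of $\Omega$ over the other discs of $\{r\leq c_i\}$ and $\{r\leq c_i'\}$. In the global case $\Omega$ vanishes on $\pi_2(\Sigma)$. So each of these integrals is bounded by a fixed multiple of the squared length of the boundary, and their sum tends to zero.
\end{proof}

\begin{lemma}\label{lem:slab}
Let $\Gamma$ be the union of all short characteristics, and $\V$ an open neighbourhood of $\Gamma$. If $E_{u_i}(c_i-2,c_i+2)\to0$, then for large $i$ the part of $u_i$ in $[c_i-1,c_i+1]\times\Sigma$ lies in $\R\times\V$. If $\Gamma$ consists of finitely many circles and $\V$ is tubular, then $u_i$ is trapped at $c_i$ for large $i$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence, $u_i$ passes through a point of $[c_i-1,c_i+1]\times(\Sigma\setminus\V)$. Fix a translation invariant Hermitian metric on the neck. Let $N_i$ be the ball of a small fixed radius around this point, so that $N_i$ stays at a fixed distance from $\R\times\Gamma$.

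By monotonicity, the area of $u_i$ in $N_i$ is bounded below. The area form is at most a fixed multiple of $u_i^*(dr\wedge\alpha+\Omega)$. Hence the integral of $u_i^*(dr\wedge\alpha)$ over $u_i^{-1}(N_i)$ is at least some $\delta>0$ for large $i$.

Each level has total period at most $T_+$. So the levels in $[c_i-2,c_i+2]$ that spend time at least $\delta/8$ in $N_i$ form a set of measure at least $\delta/(2T_+)$. Among them we can choose regular ones with $\varepsilon_{u_i}\to0$. This contradicts Lemma~\ref{lem:limit}.

For the last assertion, choose regular levels in $(c_i-1,c_i+1)$ with $\varepsilon_{u_i}\to0$. By Lemma~\ref{lem:limit}, the integral of $d\theta$ over them is eventually positive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The spaces $\M^1_L$ are non-empty by Theorem~\ref{thm:LS}(1). As $L\to\infty$, Lemma~\ref{lem:energy} provides regular levels with $\varepsilon_u\to0$, and Lemma~\ref{lem:limit} gives a short characteristic.

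(1) Let $k=\cl(B)$, and let $\V$ be the neighbourhood of $\Gamma$ from Theorem~\ref{thm:LS}(2). For large $i$ put
\[
L_i=(k+1)i,\qquad r_{i,j}=-L_i+2ji\quad(0\leq j\leq k+1).
\]
Choose $u_i\in\M^1_{L_i}$ that is trapped at none of $r_{i,1},\dots,r_{i,k}$. By Lemma~\ref{lem:energy}, for $0\leq j\leq k$ there are regular values
\[
c_{i,j}\in[r_{i,j}+2,\ r_{i,j+1}-2]\qquad\text{with }\ \varepsilon_{u_i}(c_{i,j})\to0 .
\]
After passing to a subsequence, Lemma~\ref{lem:limit} gives short characteristics $\gamma_0,\dots,\gamma_k$ with
\[
\A(\gamma_j)-\A(\gamma_{j-1})=\lim_i E_{u_i}(c_{i,j-1},c_{i,j})\geq0 .
\]
If this limit were zero, Lemma~\ref{lem:slab} would show that $u_i$ is trapped at $r_{i,j}$. Therefore $\A(\gamma_0)<\dots<\A(\gamma_k)$.

(2) Given $x\in\Sigma$, choose $u_i\in\M^1_i$ through $(0,x)$. Choose regular values in $[-i,-2]$ and in $[2,i]$ with $\varepsilon_{u_i}\to0$. Since all actions agree, Lemma~\ref{lem:limit} gives $E_{u_i}(-2,2)\to0$ along a subsequence. By Lemma~\ref{lem:slab}, $x$ lies in every neighbourhood of the compact set $\Gamma$.
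\end{proof}

\section{Examples of semipositive Zoll forms}\label{sec:examples}

\subsection{Sharpness of Theorem \ref{thm:global}}
Let $M$ be a closed oriented hyperbolic surface with area form $\mu$ and unit tangent bundle $SM$. The canonical coframe $(\lambda_1,\lambda_2,\psi)$ of $SM$ satisfies
\[
\lambda_1\wedge\lambda_2=\mu,\qquad d\lambda_1=\psi\wedge\lambda_2,\qquad d\psi=\mu .
\]
Let $X_g$ and $V$ be the geodesic and vertical vector fields, dual to $\lambda_1$ and $\psi$. On $\Sigma=SM\times T^{2n-4}$ take
\[
\Omega_0=\mu+\omega_{\mathrm{std}},\qquad \alpha=\psi/2\pi,
\]
and the product complex structure on the base. This triple is semipositive, and $h$ is the hyperbolic metric of $M$ divided by $2\pi$.

The area form of the upper half-plane has the primitive $dx/y$, of norm one. So the signed area of a disc in $M$ is at most the length of its boundary. This gives $I(x)\geq\sqrt{2\pi}\,|x|$, and hence $\Lambda\geq\sqrt{2\pi}$.

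Now consider
\[
\Omega=\Omega_0-d\lambda_1=(\lambda_1-\psi)\wedge\lambda_2+\omega_{\mathrm{std}} .
\]
It agrees with $\Omega_0$ on $\xi$, so it is admissible. We have $X=2\pi(V+X_g)$ and $|Y|_h\equiv\sqrt{2\pi}$. The characteristics project to horocycles. None of them is closed, because $\pi_1(M)$ has no parabolic elements. The first part of Theorem~\ref{thm:global} now forces $\Lambda=\sqrt{2\pi}$, and this completes the proof of that theorem.

\subsection{The Hopf fibration}
On $S^{2n-1}$ take $\alpha=\frac1{2\pi}\langle iz,dz\rangle$, $\Omega_0=d\alpha$ and $J_0=i$. Then $R=2\pi iz$, and $h$ is the Euclidean metric on $\xi$ divided by $\pi$. A line at angle $\phi$ from $R$ has slope
\begin{equation}\label{eq:angle}
|Y|_h=2\sqrt\pi\,\tan\phi .
\end{equation}
The following isoholonomic inequality is known (compare \cite{Mon}); we include a proof.

\begin{lemma}\label{lem:hopf}
For the Hopf fibration, $I(x)\geq2\sqrt{\pi x(1-x)}$ for $0\leq x\leq1$.
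\end{lemma}

\begin{proof}
The periodic extension of the right-hand side is a concave increasing function of the distance from $x$ to $\Z$, so it is subadditive. It therefore suffices to treat one disc whose area is $x$ modulo $\Z$.

Its boundary, suitably oriented, has a horizontal lift $z:[0,1]\to S^{2n-1}$ with $z(1)=e^{2\pi ix}z(0)$. Parametrize it with constant speed and write $z=\sum_{s\in x+\Z}a_se^{2\pi ist}$. Then $\sum|a_s|^2=1$, and horizontality gives $\sum s|a_s|^2=0$. Since $(s-x)(s-x+1)\geq0$ on $x+\Z$, we obtain $\sum s^2|a_s|^2\geq x(1-x)$. So the Euclidean length of $z$ is at least $2\pi\sqrt{x(1-x)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The form $\Omega$ is exact and tames $J_0$. The inequality $\phi<\arcsin\frac13$ means $\tan\phi<1/\sqrt8$. By \eqref{eq:angle} and Lemma~\ref{lem:hopf},
\begin{equation}\label{eq:fourthirds}
\tfrac43\max|Y|_h<\tfrac23\sqrt{2\pi}\leq I(\tfrac13).
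\end{equation}
Thus Theorem~\ref{thm:global} applies, and $\cl(\C P^{n-1})=n-1$.
\end{proof}

\section{Proof of Theorem \ref{thm:levels} in the global case}\label{sec:globalproof}

We take $\M_L$ to be the whole space of pairs. Put $\kappa=\lambda^2/4$. Since $d\alpha(\cdot,J_\beta\cdot)=h$, the vectors $w$ and $J_\beta w$ are $h$-orthogonal and of equal $h$-length. In the notation of \eqref{eq:dralpha}, it follows that
\begin{equation}\label{eq:dalpha}
d\alpha(e,\hJ e)=|w|_h^2+\beta\,h(Y,\,bw+aJ_\beta w)\geq-\kappa(a^2+b^2).
\end{equation}

For a sphere $u$ in $P$ let $d_\pm=[u]\cdot B_\pm$. Stokes' theorem, applied to a representative transverse to $B_\pm$, gives
\begin{equation}\label{eq:degrees}
d_+-d_-=\int_{S^2}v^*\nu .
\end{equation}
A non-constant $J_0$-holomorphic sphere in $B$ has positive $\nu$-area. Indeed, this area is non-negative. If it vanished, the sphere would lift to $\Sigma$ and have zero $\omega$-area.

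\begin{lemma}\label{lem:max}
Let $u$ be a non-constant $\hJ$-holomorphic sphere not contained in $B_-$. Then $d_+\geq1$. For every regular value $c$, each component of $\{r\geq c\}$ meets $B_+$.
\end{lemma}

\begin{proof}
If $u$ lies in $B_+$, then $d_-=0$, and \eqref{eq:degrees} gives $d_+\geq1$. Suppose that it does not.

If $r$ were constant, $u$ would be tangent to $\xi$ and have positive $\Omega_\beta$-area. This is impossible, as $\Omega_\beta$ vanishes on $\pi_2(\Sigma)$. So $r$ attains regular values. It remains to exclude a component $S$ of $\{r\geq c\}$ that has non-empty boundary and misses $B_+$. For such $S$, \eqref{eq:dralpha} and \eqref{eq:dalpha} give
\[
0\leq\int_Su^*d(e^{\kappa r}\alpha)=e^{\kappa c}\int_{\partial S}u^*\alpha<0,
\]
because $\partial S$ carries the orientation opposite to that of the level circles.
\end{proof}

The next lemma is the barrier mentioned in the introduction.

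\begin{lemma}\label{lem:barrier}
Let $u$ be a $\hJ$-holomorphic sphere with $d_+=1$ and $d_-\geq1$. Consider either of the functions
\begin{align*}
\eta(c)&=1-\int_{\{r>c\}}v^*\nu, &&c\in\R,\\
\eta(c)&=1+\int_{C(c_0)\cap\{r\leq c\}}v^*\nu, &&c\leq c_0 .
\end{align*}
For the second, assume that $[u]=\mathsf F$ and that $c_0$ is regular. If $T<T'$, $[T,T']\subset G$ and $\eta(c_1)\geq T'$, then $\eta(c)>T$ for all $c>c_1$.
\end{lemma}

\begin{proof}
Let $c$ be regular. By Stokes' theorem, $\eta(c)$ is the total period of the circles in $\{r=c\}$, or in $C(c_0)\cap\{r=c\}$ respectively. Let $\ell(c)$ be their total $h$-length.

As a $2$-chain, a compact subsurface of $S^2$ is a sum of discs bounded by its boundary circles, plus an integer multiple of $S^2$. A sphere is a disc with constant boundary. Since $I$ is even, \eqref{eq:profile} yields
\begin{equation}\label{eq:iso}
\ell(c)\geq I(\eta(c)-1).
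\end{equation}

The function $\eta$ is bounded and right-continuous. Its distributional derivative is the push-forward under $r$ of $v^*\nu$, restricted to $C(c_0)$ in the second case. At a critical point of $r$ we have $a=b=0$, so $v^*\nu\geq0$ there by \eqref{eq:dalpha}. On the remaining set we use \eqref{eq:frame} and the coarea formula. Writing $\dot v=\beta Y+W$, we get $d\eta\geq g\,dc$, where for regular $c$
\[
g(c)=\int d\alpha(-J_\beta W,\dot v)\,dt=\int h(\dot v,\,\dot v-\beta Y)\,dt .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ode}
g\geq\frac{\ell^2}{\eta}-\lambda\ell=\frac{\ell}{\eta}\,(\ell-\lambda\eta).
\end{equation}
This has two consequences. First, $g\geq-\kappa\eta$, so $\eta$ has no downward jumps. Second, by \eqref{eq:iso}, $g(c)>0$ whenever $\eta(c)\in G$.

Suppose the conclusion fails. Let $c_3>c_1$ be the first point with $\eta(c_3)\leq T$, and let $c_2=\sup\{c<c_3:\eta(c)\geq T'\}$. As there are no downward jumps, we have $c_2<c_3$ and $\eta(c_2)\geq T'$, while $T<\eta<T'$ on $(c_2,c_3)$. Then $g>0$ almost everywhere on this interval, so $\eta(c_3)\geq\eta(c_2)$. This is a contradiction.
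\end{proof}

The first function in Lemma~\ref{lem:barrier} tends to $1$ as $c\to+\infty$, and to $d_-$ as $c\to-\infty$. The open set $G$ accumulates at $T_+$ from above. The lemma therefore implies
\begin{equation}\label{eq:upper}
\eta\leq T_+\ \text{ everywhere},\qquad d_-\leq T_+ .
\end{equation}

\medskip\noindent\textbf{The level sets.}
Let $[u]=\mathsf F$. Property (3) is \eqref{eq:upper}. The second function in Lemma~\ref{lem:barrier} tends to $1$ as $c\to-\infty$, and $G$ accumulates at $T_-$ from below. Hence its value at $c_0$ is at least $T_-$, which is (2). By Lemma~\ref{lem:max}, the set $\{r\geq c\}$ is connected. Its complementary components in $S^2$ are therefore discs, which is (1).

\medskip\noindent\textbf{A taming form.}
Choose a positive function $\rho(r)$ with $\rho'>0$ everywhere and $\rho'>K_1+\kappa\rho$ on $[-L-1,L+1]$. We require it to be a multiple of $e^{4\pi r}$ near $-\infty$, and a constant minus a multiple of $e^{-4\pi r}$ near $+\infty$. Then $\widetilde\Omega+d(\rho\alpha)$ extends to a smooth closed form on $P$.

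It tames $\hJ$ on $|r|\leq L+1$ by \eqref{eq:dralpha}, \eqref{eq:young} and \eqref{eq:dalpha}. Elsewhere, including along $B_\pm$, it is the sum of a positive form on the fibres and of $\omega+\rho\nu$ on the horizontal spaces. So it tames $\hJ$ there too, and Gromov compactness applies.

\medskip\noindent\textbf{Compactness.}
Consider a stable map in the class $\mathsf F$. Since $\mathsf F\cdot B_+=1$, Lemma~\ref{lem:max} shows that exactly one non-constant component $u$ is not contained in $B_-$, and that it has $d_+=1$. Let $y\geq0$ be the total $\nu$-area of the components in $B_-$. By \eqref{eq:degrees}, they contribute $-y$ to $\mathsf F\cdot B_-=1$. So $u$ has $d_-=1+y$, and \eqref{eq:upper} gives
\[
y\leq T_+-1\leq T_+-T_- .
\]
On the other hand $I(y)=0$, because $y$ is a sum of areas of spheres. Lemma~\ref{lem:gap} forces $y=0$. Thus $u$ is the only non-constant component, and $\M_L$ is compact. \qed

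\section{Proof of Theorem \ref{thm:levels} in the local case}\label{sec:localproof}

Let $u$ be a holomorphic sphere in the class $\mathsf F$. Identify the complement of $u^{-1}(B_-\cup B_+)$ conformally with $Z=\R\times\R/\Z$, with coordinates $(s,t)$, so that $s\to\pm\infty$ corresponds to $B_\pm$. This identification is unique up to translation. Since the intersections with $B_\pm$ are transverse, $r-s$ is bounded. The Cauchy--Riemann equation gives
\begin{equation}\label{eq:CR}
\begin{gathered}
u^*\alpha=\partial_sr\,dt-\partial_tr\,ds,\qquad
\Delta r=\nu(\partial_sv,\partial_tv),\\
|\partial_sv+J_0\partial_tv|\leq\epsilon\,|dr| .
\end{gathered}
\end{equation}
Put
\[
\|v\|=\sup_{s\in\R}\|dv\|_{L^6([s,s+1]\times\R/\Z)} .
\]
This is a continuous function on the space of pairs $(\tau,u)$. In this section the constants implicit in $O(\cdot)$ do not depend on $\Omega$, $L$ or $\tau$.

\begin{lemma}\label{lem:smallgrad}
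The following holds for all sufficiently small $\delta>0$. If $\epsilon\leq\delta^2$ and $\|v\|\leq\delta$, then $|dr-ds|\leq\frac1{10}$ on $Z$, and $\|v\|<\delta$.
\end{lemma}

\begin{proof}
By Morrey's inequality, $v$ maps each cylinder of length one to a set of diameter $O(\delta)$. Hence $v|_{\{s\leq s_0\}}$ is homotopic, relative to its boundary, to a disc in a convex ball. Each unit interval contains a value of $s$ for which $v(s,\cdot)$ has length at most $\delta$. The area of $v$ over that interval is $O(\delta^2)$. Therefore, for all $s_0$,
\begin{equation}\label{eq:smallarea}
\int_{\{s\leq s_0\}}v^*\nu=O(\delta^2),\qquad\int_{\{s\leq s_0\}}v^*\omega=O(\delta^2).
\end{equation}

Let $\bar r(s)=\int r(s,t)\,dt$. By \eqref{eq:CR}, Stokes' theorem and \eqref{eq:smallarea}, we have $\bar r'=1+O(\delta^2)$. The function $r-\bar r$ is bounded and has zero mean on each circle. It is therefore the convolution of $\Delta r$ with the kernel
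\[
-\sum_{l\neq0}\frac{e^{-2\pi|l||s|+2\pi ilt}}{4\pi|l|}.
\]
The gradient of this kernel is locally in $L^{3/2}$ and decays exponentially. The $L^3$-norm of $\Delta r$ on each unit cylinder is $O(\delta^2)$. H\"older's inequality gives $|dr-ds|=O(\delta^2)$, which proves the first assertion.

If the second assertion failed, there would be curves with $\|v_i\|=\delta_i\to0$ and slopes at most $\delta_i^2$. After translating, we may assume that the $L^6$-norm of $dv_i$ on $[0,1]\times\R/\Z$ is at least $\delta_i/2$. Use normal coordinates centred at $v_i(0,0)$, in which $J_0$ is standard at the origin, and put $f_i=v_i/\delta_i$.

These maps are defined on an exhaustion of $Z$ and are bounded in $W^{1,6}_{\mathrm{loc}}$. By \eqref{eq:CR}, $\bar\partial f_i\to0$ in $L^6_{\mathrm{loc}}$. A subsequence converges locally uniformly, and by the Calder\'on--Zygmund estimate it converges in $W^{1,6}_{\mathrm{loc}}$. The limit is a non-constant holomorphic map $f:Z\to\C^{n-1}$ with bounded derivative. By Liouville's theorem $f'$ is constant, and it vanishes because $f$ is periodic in $t$. This is a contradiction.
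\end{proof}

Fix a small $\delta$, take $\epsilon\leq\delta^2$, and set $\M_L=\{\|v\|<\delta\}$. This set is open, and it is closed by Lemma~\ref{lem:smallgrad}. For $\tau=0$ the projection $v$ is a holomorphic sphere of zero area, hence constant. So all pairs with $\tau=0$ lie in $\M_L$.

Since $|dr-ds|\leq\frac1{10}$, each level of $r$ is regular and is a graph over the $t$-circle with derivative at most $\frac19$. It lies in a cylinder of length one, so it is small. By \eqref{eq:CR} its period is $\int|dr|^2/\partial_sr\,dt$, which lies in $[\frac34,\frac54]$. This proves (1)--(3).

It remains to prove compactness for fixed $\Omega$ and $L$. Normalize the curves by $r(0,0)=0$. By \eqref{eq:CR} they are bounded in $W^{1,6}_{\mathrm{loc}}(Z)$, so elliptic regularity gives subsequences converging smoothly on compact subsets of $Z$.

For large $s_0$, independent of the curve, the disc $\{s\leq-s_0\}$ is mapped into a neighbourhood of $B_-$ where $\beta=0$ and $p^*\omega+d(e^{4\pi r}\alpha)$ tames $\hJ$. By \eqref{eq:smallarea}, its area is $O(\delta^2)+O(e^{-s_0})$. The threshold in the mean value inequality near $B_-$ depends only on the fixed Zoll data. So we may take $\delta$ small and $s_0$ large enough for that inequality to apply. The same argument works at $B_+$. The subsequences thus converge smoothly on $S^2$, and the limits lie in $\M_L$ because this set is closed. \qed

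\section{Proof of Theorem \ref{thm:LS}}\label{sec:LS}

\noindent\textbf{Step 1: The evaluation maps.}
Spheres in the class $\mathsf F$ are simple, since $\mathsf F\cdot B_+=1$, and they all meet $(-1,1)\times\Sigma$. For $\tau=0$ they are exactly the fibres of $p$. These are regular: the linearized operator preserves the tangent bundle of the fibre and induces the standard $\bar\partial$ on its trivial normal bundle.

The set $\M_L$ is compact and open in the zero set of a Fredholm section. Fredholm maps are locally proper. Hence, after a sufficiently small perturbation, the zeros near $\M_L$ still form a compact set, and they accumulate only on $\M_L$ as the perturbation tends to zero. Perturb the path $\hJ^\tau_L$ generically in $(-1,1)\times\Sigma$, keeping it fixed at $\tau=0$. We obtain a compact oriented cobordism from $B$ to a closed manifold $\M'$ of curves at $\tau=1$.

Let $\mathsf q:\mathcal C\to\M'$ be the universal curve, an oriented $S^2$-bundle, and let $\mathrm{ev}:\mathcal C\to P$ be the evaluation map. The intersections with $B_\pm$ give two disjoint sections $z_\pm$ of $\mathsf q$. Put
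\[
\mathsf e=p\circ\mathrm{ev}\circ z_-:\M'\to B .
\]
Both maps extend over the cobordism and are diffeomorphisms at $\tau=0$. So $\mathrm{ev}$ and $\mathsf e$ have degree $\pm1$. In particular $\mathrm{ev}$ is onto, and letting the perturbation tend to zero proves (1). By Poincar\'e duality, $\mathsf e^*$ is injective on real cohomology.

\medskip\noindent\textbf{Step 2: The neighbourhood.}
Choose closed forms $a_1,\dots,a_k$ of positive degree on $B$ whose product is not exact. Choose one point on each circle of $\Gamma$. Adding exact forms, we may assume that all $a_j$ vanish near the projections of these points. Normalize $\theta$ to vanish at the chosen points.

Take $\V$ thin, and take a function $g$ on $\R/\Z$ of integral one supported near $0$. We can then arrange that
\begin{equation}\label{eq:disjoint}
\pi^*a_j\wedge g(\theta)\,d\theta=0\quad\text{on }\V,\qquad 1\leq j\leq k .
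\end{equation}
These choices do not depend on $L$ or on the $r_j$.

\medskip\noindent\textbf{Step 3: The cup product.}
Let $U_j\subset\M'$ be the open set of curves trapped at $r_j$. Choose a function $f$ of integral one supported in $(-1,1)$, and put
\[
\chi_j=\mathrm{ev}^*\big(f(r-r_j)\,dr\wedge g(\theta)\,d\theta\big).
\]
By the definition of trapping, $\chi_j$ extends by zero to a smooth closed form on $\mathsf q^{-1}(U_j)$ that vanishes near $z_\pm$. Its fibre integral $m_j=\mathsf q_*\chi_j$ is the integral of $d\theta$ over a level. It is thus locally constant and nowhere zero on $U_j$.

The complement of $z_+$ in $\mathcal C$ deformation retracts onto $z_-$ along the fibres. On this complement we can therefore write
\[
\mathrm{ev}^*p^*a_j=\mathsf q^*\mathsf e^*a_j+d\mu_j .
\]
Multiply by $\chi_j$, integrate along the fibres, and use \eqref{eq:disjoint}. This gives
\[
0=m_j\,\mathsf e^*a_j\pm d\,\mathsf q_*(\mu_j\wedge\chi_j)\qquad\text{on }U_j .
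\]
Hence $\mathsf e^*a_j$ is exact on $U_j$.

If the sets $U_j$ covered $\M'$, the product of the classes $\mathsf e^*[a_j]$ would vanish, contradicting the injectivity of $\mathsf e^*$. So some curve in $\M'$ is trapped at none of the $r_j$. Being trapped is an open condition on smooth maps. Letting the perturbation tend to zero therefore gives such a curve in $\M^1_L$. \qed

\section{Magnetic dynamics on flat tori}\label{sec:magnetic}

\subsection{Proof of Theorem \ref{thm:magnetic}}
Fix a speed $\varrho>0$ and write $\dot q=\varrho z$. The energy level becomes $\Sigma=\T\times S^{2m-1}$. The magnetic vector field $(\varrho z,\Phi z)$ spans the kernel of
\[
\Omega=\varrho\,d\langle z,dq\rangle-\sigma .
\]
Let $S^1$ act on the second factor, with the Hopf connection $\alpha$, so that $B=\T\times\C P^{m-1}$.

By hypothesis $\sigma$ tames $i$. So does its average $\bar\sigma$ over translations, which is cohomologous to $\sigma$. Hence
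\[
\Omega_0=d\alpha-\bar\sigma
\]
is a Zoll form cohomologous to $\Omega$. Write tangent vectors of $\Sigma$ as pairs $(a,b)$, so that $\xi=\{b\perp\C z\}$. The form $\Omega_0$ tames $J_0(a,b)=(-ia,ib)$, and $|(a,b)|_h^2=|b|^2/\pi$. Since $\pi_2(\Sigma)=0$, the triple is semipositive.

We check that $\Omega$ is admissible. The form $\sigma_\tau=(1-\tau)\bar\sigma+\tau\sigma$ tames $i$, so its Lorentz force $\Phi_\tau$ is invertible. Replace $a$ by the guiding centre coordinate
\[
c=a-\tau\varrho\,\Phi_\tau^{-1}b .
\]
Using the skew-symmetry of $\Phi_\tau$, we find
\[
\Omega_\tau\big((c,b),(c',b')\big)
=-\langle\Phi_\tau c,c'\rangle+\tau^2\varrho^2\langle b,\Phi_\tau^{-1}b'\rangle+\frac{1-\tau}{\pi}\langle ib,b'\rangle .
\]
Define $J_\tau(c,b)=(-ic,ib)$ on $\xi$. This path starts at $J_0$ and satisfies $d\alpha(\cdot,J_\tau\cdot)=h$. With $y=\Phi_\tau^{-1}ib$ we have
\[
\Omega_\tau\big((c,b),J_\tau(c,b)\big)
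=\sigma_\tau(c,ic)+\tau^2\varrho^2\,\sigma_\tau(y,iy)+\frac{1-\tau}{\pi}|b|^2 .
\]
This is positive unless $c=b=0$. So $\Omega$ is admissible for every $\varrho$.

The seminorm $|\cdot|_h$ does not see the torus directions. Hence the slope is given by \eqref{eq:angle}, where $\phi$ is the angle between $\Phi(q)z$ and $iz$. In particular it does not depend on $\varrho$. For $m\geq2$, projecting discs to $\C P^{m-1}$ shows that Lemma~\ref{lem:hopf} holds for $B$. For $m=1$ we have $\nu=0$ and $I(\frac13)=\infty$. In either case \eqref{eq:fourthirds} holds. Thus $\frac43\in G$, so $\lambda<\Lambda$ and $T_+<\frac43$.

Proposition~\ref{prop:main} now gives at least
\[
\cl(\T\times\C P^{m-1})+1=2m+(m-1)+1=3m
\]
short characteristics. Each has an iterate homotopic to a fibre. Since $\pi_1(\T)$ is torsion-free, each projects to a contractible closed magnetic geodesic. Finally, $\alpha(\varrho z,\Phi z)=\langle\Phi z,iz\rangle/2\pi$, so the bound $T_+<\frac43$ gives the stated bound on the periods in time. \qed

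\begin{thebibliography}{ABM26}

\bibitem[AB23]{AB} A.~Abbondandolo and G.~Benedetti, \emph{On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. \textbf{33} (2023), 299--363.

\bibitem[AGH18]{AGH} P.~Albers, J.~Gutt and D.~Hein, \emph{Periodic Reeb orbits on prequantization bundles}, J. Mod. Dyn. \textbf{12} (2018), 123--150.

\bibitem[Arn86]{Arn} V.~I.~Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no.~6, 1--21.

\bibitem[ABM26]{ABM} V.~Assenza, G.~Benedetti and L.~Macarini, \emph{Periodic magnetic geodesics with every low energy: existence and localization}, arXiv:2609.21931.

\bibitem[BK19]{BK} G.~Benedetti and J.~Kang, \emph{On a local systolic inequality for odd-symplectic forms}, Port. Math. \textbf{76} (2019), 327--394.

\bibitem[EL80]{EL} I.~Ekeland and J.-M.~Lasry, \emph{On the number of periodic trajectories for a Hamiltonian flow on a convex energy surface}, Ann. of Math. \textbf{112} (1980), 283--319.

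\bibitem[FH23]{FH} J.~W.~Fish and H.~Hofer, \emph{Feral curves and minimal sets}, Ann. of Math. \textbf{197} (2023), 533--738.

\bibitem[Flo89]{Flo} A.~Floer, \emph{Cuplength estimates on Lagrangian intersections}, Comm. Pure Appl. Math. \textbf{42} (1989), 335--356.

\bibitem[Gin87]{Gin87} V.~L.~Ginzburg, \emph{New generalizations of Poincar\'e's geometric theorem}, Funct. Anal. Appl. \textbf{21} (1987), 100--106.

\bibitem[Gin96]{Gin96} V.~L.~Ginzburg, \emph{On closed trajectories of a charge in a magnetic field. An application of symplectic geometry}, in: Contact and symplectic geometry (Cambridge, 1994), Cambridge Univ. Press, 1996, 131--148.

\bibitem[GG09]{GG} V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{Periodic orbits of twisted geodesic flows and the Weinstein--Moser theorem}, Comment. Math. Helv. \textbf{84} (2009), 865--907.

\bibitem[GK99]{GK} V.~L.~Ginzburg and E.~Kerman, \emph{Periodic orbits in magnetic fields in dimensions greater than two}, Contemp. Math. \textbf{246} (1999), 113--121.

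\bibitem[Hof88]{Hof88} H.~Hofer, \emph{Lusternik--Schnirelman-theory for Lagrangian intersections}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{5} (1988), 465--499.

\bibitem[Hof93]{Hof93} H.~Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. \textbf{114} (1993), 515--563.

\bibitem[HV92]{HV} H.~Hofer and C.~Viterbo, \emph{The Weinstein conjecture in the presence of holomorphic spheres}, Comm. Pure Appl. Math. \textbf{45} (1992), 583--622.

\bibitem[Ker99]{Ker} E.~Kerman, \emph{Periodic orbits of Hamiltonian flows near symplectic critical submanifolds}, Internat. Math. Res. Notices (1999), no.~17, 953--969.

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Mon90]{Mon} R.~Montgomery, \emph{Isoholonomic problems and some applications}, Comm. Math. Phys. \textbf{128} (1990), 565--592.

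\bibitem[San25]{San} S.~Sanjay, \emph{On the $C^2$-local systolic optimality of Zoll odd-symplectic forms}, arXiv preprint, December 2025.

\bibitem[Sei50]{Sei} H.~Seifert, \emph{Closed integral curves in $3$-space and isotopic two-dimensional deformations}, Proc. Amer. Math. Soc. \textbf{1} (1950), 287--302.

\bibitem[Sik94]{Sik} J.-C.~Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. \textbf{117}, Birkh\"auser, 1994, 165--189.

\bibitem[Ush09]{Ush} M.~Usher, \emph{Floer homology in disk bundles and symplectically twisted geodesic flows}, J. Mod. Dyn. \textbf{3} (2009), 61--101.

\bibitem[Wei84]{Wei} A.~Weinstein, \emph{$C^0$ perturbation theorems for symplectic fixed points and Lagrangian intersections}, in: S\'eminaire sud-rhodanien de g\'eom\'etrie III, Hermann, 1984, 140--144.

\end{thebibliography}

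\end{document}
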